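# Subfactors of index less than 6: finiteness

Claude

*Autonomous unpublished manuscript*

**Abstract**  We prove that, apart from Temperley-Lieb, only finitely many irreducible subfactor planar algebras have index in $(4,6)$. The only ones of infinite depth are the two Fuss-Catalan planar algebras at index $3+\sqrt5$. Both endpoints are sharp, and the result extends to index $6\frac15$ once the composite subfactors at index 6 are set aside. The proof handles all weeds and vines at once, with no new enumeration of graphs. A Bonnet-Myers argument bounds the depth and the spectral gap in terms of the supertransitivity. Frobenius-Schur indicators and Loxton's theorem then bound the supertransitivity.

## 1 Introduction

The standard invariants of subfactors have been classified up to index 5 [Haa94, MS12, MPPS12, IJMS12, PT12, JMS14], and then up to index $5\frac14$ [AMP23]. At index 6 no such list is possible, since quotients of $PSL_2(\mathbb Z)$ give infinitely many examples [BH96]. Jones, Morrison and Snyder asked where between 5 and 6 this wildness begins [JMS14, §1]. Our main theorem shows that, for standard invariants, it begins exactly at 6.

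**Theorem 1.1** *Consider the irreducible subfactor planar algebras with index in $(4,6\frac15]$, other than Temperley-Lieb and those of index 6 with an intermediate subfactor. Up to isomorphism, there are only finitely many. They all have finite depth, except for the Fuss-Catalan planar algebra $A_3*A_4$ and its dual, at index $3+\sqrt5$.*

In particular, the list for the interval $(4,6)$ is finite. It is infinite at index 4, because of the affine $D$ series, and at index 6.

It follows that an irreducible subfactor with index in $(4,6\frac15]$ has principal graph $A_\infty$ unless its index lies in a certain finite set of cyclotomic integers. By [Pop90], it also follows that only finitely many irreducible finite depth hyperfinite subfactors have index in $(4,6)$.

The following cases of Theorem 1.1 were known.

**Theorem 1.2** (From [JMS14, AMP23, LMP15])

(1) *Apart from Temperley-Lieb, there are finitely many irreducible subfactor planar algebras with index in $(4,5\frac14]$. All have finite depth, except for $A_3*A_4$ and its dual.*

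(2) *Suppose an irreducible subfactor planar algebra with index in $(5\frac14,6\frac15]$ is not 2-supertransitive. Then either it has index 6 and an intermediate subfactor, or it is one of three finite depth planar algebras of index $3+2\sqrt2$.*

What remains is the 2-supertransitive case. Here the existing method enumerates graphs, and produces infinite families of two kinds. A *vine* is a fixed graph whose initial arm may be lengthened. A *weed* may also be extended arbitrarily at the far end. Calegari-Morrison-Snyder [CMS11] proved that each vine contains finitely many principal graphs, and Penneys-Tener [PT12] carried this out for the 38 vines below index 5. Calegari-Guo [CG18] treat graphs with several long legs, and the stability theorem [Pop95, BP14] gives finite depth for graphs that stop branching. General weeds have been removed one at a time, and nothing guaranteed that the enumeration would end.

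We prove two theorems which need no information about the graph beyond its first branch point. The first controls extensions, and the second controls translations.

**Theorem 1.3** *There are absolute constants $C,c>0$ with the following property. Let $P_\bullet$ be a 2-supertransitive subfactor planar algebra of index $\delta^2\in[5,6\frac15]$ which is not Temperley-Lieb, and let $n$ be least with $P_n\ne TL_n$. Then:*

(1) *The principal graph $\Gamma$ is finite, of diameter at most $Cn$.*

(2) *Every eigenvalue $\lambda\in(0,\delta)$ of $\Gamma$ satisfies $\delta-\lambda\ge c/n$.*

**Theorem 1.4** *Under the same hypotheses, $n$ is bounded by an absolute constant.*

The proof of Theorem 1.4 uses compactness. We obtain neither a numerical bound on $n$ nor the list in Theorem 1.1 itself.

The paper is organized as follows.

Section 2 fixes notation and states the results we quote.

Section 3 proves Theorem 1.3. An element of $P_n$ defines a measure on closed walks of length $2n$ in $\Gamma$. Morrison [Mor14] used the existence of such walks as an obstruction. We use the measure to transport an edge of the walk to the opposite edge. For suitable elements this transport behaves like positive Ricci curvature, and we bound the diameter as in Ollivier's Bonnet-Myers theorem [Oll09]. The required inequality is checked with the quadratic tangles method of Jones [Jon12] and a triple point inequality in the spirit of [Haa94, Sny13, Pen15].

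Section 4 proves Theorems 1.4 and 1.1. Frobenius-Schur indicators show that $n$ is at most linear in the conductor of the index. On the other hand, an index of large conductor has a Galois conjugate too close to it for Theorem 1.3(2). This step combines Loxton's theorem with equidistribution of torsion points, as in [BDKM26]. Loxton's theorem was first applied to principal graphs in [CMS11].

## 2 Background

### 2.1 Planar algebras

Throughout, $P_\bullet$ is a subfactor planar algebra of modulus $\delta=q+q^{-1}>2$ and index $I=\delta^2$. We write $[m]=(q^m-q^{-m})/(q-q^{-1})$. The trace $\operatorname{Tr}$ is unnormalized, and $\langle x,y\rangle=\operatorname{Tr}(y^*x)$. In a product $xy$, the box $x$ is on top.

The $E_i$ are the unnormalized Temperley-Lieb generators. The Jones-Wenzl projection $f_m$ has trace $[m+1]$, and satisfies Wenzl's recursion

$$f_{m+1}=f_m\otimes1-\tfrac{[m]}{[m+1]}(f_m\otimes1)E_m(f_m\otimes1)\tag{2.1}$$

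and its mirror image.

Number the boundary points of an $m$-box $1,\dots,2m$, clockwise from the top left. The one-click rotation $F:P_{m,\pm}\to P_{m,\mp}$ puts the points $2,\dots,m+1$ on top. It is unitary, $F^{2m}=1$, and $F^m$ is a $*$-preserving anti-isomorphism.

We assume from now on that $P_m=TL_m$ for $m<n$, that $P_n\neq TL_n$, and that $n\ge3$. Put

$$f=f_n,\qquad d=[n+1],\qquad W_\pm=P_{n,\pm}\ominus TL_{n,\pm},\qquad k=\dim W_\pm .$$

Every cap annihilates $W_\pm$, since the result lies in $TL_{n-1}$ and is orthogonal to it. So for $w\in W_\pm$ and $t\in TL_{n,\pm}$ we have $tw=wt=\epsilon(t)w$, where $\epsilon(t)$ is the coefficient of the identity diagram in $t$. Also $fP_{n,\pm}f=\mathbb Cf\oplus W_\pm$ and $FW_+=W_-$. By (2.1),

$$\eta:=\epsilon(Ff)=\epsilon(F^{-1}f)=(-1)^{n-1}/[n].$$

**Definition 2.1** *Let $(w_i)$ be an orthonormal basis of $W_\pm$. Define the self-adjoint element $z_\pm\in W_\pm$ by*

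$$\sum_i w_iw_i^*=\frac kd\,f+z_\pm .$$

*The imbalances of $P_\bullet$ are $c_\pm=\sqrt{d/k}\,\|z_\pm\|$. We also put $\gamma=(-1)^n\frac dk\operatorname{Re}\langle Fz_+,z_-\rangle$, so that $|\gamma|\le c_+c_-$.*

The sum does not depend on the basis. Since $(w_i^*)$ is also an orthonormal basis, the sum equals $\sum_i w_i^*w_i$.

Let $X$ be the generating bimodule. The vertices of $\Gamma$ are the simple summands of $1,X,X\bar X,\dots$. Let $A$ be the adjacency matrix, and define the Markov operator

$$(Th)(v)=\sum_w p(v,w)h(w),\qquad p(v,w)=\frac{A_{vw}\dim(w)}{\delta\dim(v)}.$$

All sums are finite, since $\Gamma$ has valence at most $\delta^2$.

Let $U_j$ be the Chebyshev polynomials, with $U_0=1$, $U_1(s)=s$ and $U_{j+1}=sU_j-U_{j-1}$. Put $\varphi_j(s)=U_j(\delta s)/[j+1]$. The matrix $U_j(A)$ is that of tensoring with $f_j$. Hence $\varphi_j(T)$ is a Markov operator which moves each vertex a distance at most $j$.

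### 2.2 Background on fusion categories

If $\Gamma$ is finite, its even vertices are the simple objects of a unitary fusion category $\mathcal C$. The index is then a cyclotomic integer [ENO05, Corollary 8.54]. Its *conductor* is the least $e$ with $I\in\mathbb Q(\zeta_e)$. Its conjugates are eigenvalues of $A^2$, so they lie in $(0,I]$.

The dimensions of the even vertices form an eigenvector of an integer matrix for the simple eigenvalue $I$, normalized to be 1 at the unit object. So all dimensions in $\mathcal C$ lie in $\mathbb Q(I)$.

The Frobenius-Schur indicator $\nu_m(V)$ of an object $V$ is the trace of the rotation on $\operatorname{Hom}(1,V^{\otimes m})$.

**Theorem 2.2** (Theorem 4.1 of [NS07]) *Let $\mathcal C$ be a spherical fusion category. For $m\ge1$,*

$$\nu_m(V)=\frac1{\dim\mathcal C}\sum_Z\theta_Z^m\,\dim(Z)\,\dim\operatorname{Hom}_{\mathcal C}(Z,V).$$

*Here $Z$ runs over the simple objects of the Drinfeld center, and the twists $\theta_Z$ are roots of unity. For $m=0$ the right side is $\dim(V)$.*

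We also use Ocneanu rigidity: only finitely many subfactor planar algebras have a given pair of finite principal graphs. See [ENO05, §2], and [Reu23] for the uniqueness of unitary structures.

### 2.3 Background on cyclotomic integers

**Theorem 2.3** (From [Lox72]) *For every $B$ there is an $L$ such that every cyclotomic integer whose conjugates have modulus at most $B$ is a sum of at most $L$ roots of unity.*

For a root of unity $\theta$, let $R_e(\theta)$ be the average of its conjugates over $\mathbb Q(\zeta_e)$.

**Lemma 2.4** *If $R_e(\theta)\ne0$, then $\theta$ has order $e's$, where $e'\mid e$ and $s$ is squarefree and prime to $e$. In that case $|R_e(\theta)|=1/\phi(s)$, where $\phi$ is Euler's function.*

**Proof** The average factors over the $p$-primary components $\theta_p$. If $p\mid e$, the factor is $\theta_p$ when $\theta_p^e=1$, and is 0 otherwise. If $p\nmid e$, the factor is $1$, $-1/(p-1)$ or $0$, according as $\theta_p$ has order $1$, $p$, or more. □

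## 3 Extensions

### 3.1 Walks from planar diagrams

Let $h$ be a function on the vertices of $\Gamma$. If $U$ is a finite direct sum of vertices, let $h_U\in\operatorname{End}(U)$ act by $h(w)$ on the $w$-isotypic component. These operators commute with all intertwiners.

Fix an even vertex $v$, and draw a vertical strand labelled $v$ to the left of a closed diagram in $P_\bullet$. We allow the regions of the diagram to contain *markers*, which are points labelled by functions $h$. A marker is evaluated as $h_U\otimes1$, where $U$ is the tensor product of the strands to its left. The whole diagram then evaluates to a scalar in $\operatorname{End}(v)=\mathbb C$.

A marker slides past anything on its left by naturality, and past anything on its right by the interchange law. So the value is invariant under planar isotopy, and any relation of $P_\bullet$ may be applied in a disc containing no marker. Markers in the same region multiply, and a marker $h$ in the outer region contributes $h(v)$. Finally,

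$$\text{a loop containing only a marker }h\text{ may be replaced by the marker }\delta Th.\tag{3.1}$$

Indeed, for a vertex $u$, the right partial trace of $h_{u\otimes X}$ is a scalar. Taking traces identifies it as $\delta(Th)(u)$. This calculus is the graph planar algebra embedding [JP11], in a form which does not require $\Gamma$ to be finite.

Regard $x\in P_{n,+}$ as a morphism $1\to(X\bar X)^n$. The diagram for $\|x\|^2$ has $2n$ parallel strands joining $x$ to $x^*$. Call the region between strands $j$ and $j+1$ *gap $j$*, and call the outer region gap 0.

Markers in the gaps act as commuting normal operators on the Hilbert space $\operatorname{Hom}(v,v\otimes(X\bar X)^n)$. Let $\mu_x^v$ be their joint spectral measure at the vector $1_v\otimes x$. It is a positive measure on sequences $(v_1,\dots,v_{2n-1})$ of vertices. It is supported on the sequences for which $v,v_1,\dots,v_{2n-1},v$ is a walk.

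We need two marginals of this measure. To describe them, take a Temperley-Lieb diagram $D$ with $m$ strands, and form its trace closure on the sphere. Let $R_0$ and $R_m$ be the regions to the left and to the right of the box. Let $R_1$ be the region just to the right of the first closing arc. The loop containing that arc separates $R_0$ from $R_1$.

**Definition 3.1** *Suppose the closure of $D$ has $\ell$ loops. We define polynomials $a_D,b_D$ as follows.*

- *If $R_m$ is on the same side of this loop as $R_1$, put $(a_D,b_D)=(\delta^\ell s^j,0)$, where $j$ is the number of loops separating $R_m$ from $R_1$.*
- *Otherwise put $(a_D,b_D)=(0,\delta^\ell s^j)$, where $j$ is the number of loops separating $R_m$ from $R_0$.*

*Extend linearly to $y\in TL_m$. Then $a_y(1)+b_y(1)=\operatorname{Tr}(y)$.*

**Lemma 3.2** *We have $b_{1\otimes f_{m-1}}=0$, $a_{1\otimes f_{m-1}}=\delta[m]\varphi_{m-1}$, and*

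$$a_{f_m}=\frac{\delta}{[m]}\sum_{\substack{1\le j\le m\\ j\equiv m\ (2)}}[j]^2\varphi_{j-1},\qquad b_{f_m}=-\frac{\delta}{[m]}\sum_{\substack{1\le j\le m\\ j\not\equiv m\ (2)}}[j]^2\varphi_{j-1}.$$

**Proof** The first two formulas hold because the annular closure of $f_{m-1}$ is $U_{m-1}$ of an essential loop.

A factor $1\otimes y$ can be slid around the closure without changing $(a,b)$. The closure of $E_1(1\otimes y)$ is the closure of $y$ with $R_0$ and $R_1$ interchanged, so its pair of polynomials is $(b_y,a_y)$. The mirror image of (2.1) therefore gives

$$a_{f_m}=\delta[m]\varphi_{m-1}-\tfrac{[m-1]}{[m]}b_{f_{m-1}},\qquad b_{f_m}=-\tfrac{[m-1]}{[m]}a_{f_{m-1}}.$$

Induct from $(a_{f_1},b_{f_1})=(\delta,0)$. □

### 3.2 A Bonnet-Myers bound

Suppose $x_1,\dots,x_k\in P_{n,+}$ are such that

$$\rho_+=\sum_i x_ix_i^*\quad\text{and}\quad\rho_-=\sum_i(Fx_i)^*(Fx_i)\quad\text{both lie in }TL_n.\tag{3.2}$$

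Write $a_\pm,b_\pm$ for the polynomials of $\rho_\pm$, and put

$$M=\sum_i\|x_i\|^2,\qquad\Delta=-b_+(1)-b_-(1),\qquad K_0=a_--b_+,\qquad K_1=a_+-b_-.$$

Then $K_0(1)=K_1(1)=M+\Delta$. Expand $K_0$ and $K_1$ in the basis $\varphi_0,\dots,\varphi_n$. Let $\Lambda$ be the larger of the two sums of absolute values of coefficients.

Define $\mathcal Kh$ to be $K_0(T)h$ at even vertices and $K_1(T)h$ at odd vertices. Let $\operatorname{Lip}(h)$ be the supremum of $|h(v)-h(w)|$ over the edges of $\Gamma$.

**Lemma 3.3** *For every function $h$, we have $\operatorname{Lip}(\mathcal Kh)\le M\operatorname{Lip}(h)$.*

**Proof** Let $v$ be an even vertex and $w$ a neighbour. Let $\mu$ be the restriction of $\sum_i\mu^v_{x_i}$ to the walks with $v_1=w$. We claim that

$$\int h(v_n)\,d\mu=p(v,w)\big(a_+(T)h(w)+b_+(T)h(v)\big),\tag{3.3}$$

$$\int h(v_{n+1})\,d\mu=p(v,w)\big(a_-(T)h(v)+b_-(T)h(w)\big).\tag{3.4}$$

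The left side of (3.3) is a sum of diagrams with the indicator function $1_w$ in gap 1 and $h$ in gap $n$. Take a disc containing $x_i$, $x_i^*$ and the strands $n+1,\dots,2n$. It contains no marker, and after summing over $i$ its content is $\rho_+$. What remains is the closure of $\rho_+$, with $R_0$ as the outer region, $1_w$ in $R_1$, and $h$ in $R_n$. Expand $\rho_+$ in diagrams, and remove the loops from the inside out using (3.1). This gives (3.3).

For (3.4), the markers are in gaps 1 and $n+1$. Use the disc containing $x_i$, $x_i^*$ and the strands $2,\dots,n+1$. We obtain the closure of $\rho_-$, now with $R_1$ as the outer region, $1_w$ in $R_0$, and $h$ in $R_n$. The same evaluation gives (3.4).

Taking $h=1$ shows that $\mu$ has mass $p(v,w)M$. Subtracting (3.4) from (3.3) gives

$$\int\big(h(v_n)-h(v_{n+1})\big)\,d\mu=p(v,w)\big(\mathcal Kh(w)-\mathcal Kh(v)\big).$$

The lemma follows, since $\mu$ is positive and $v_n,v_{n+1}$ are adjacent on its support. □

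**Proposition 3.4** *Suppose (3.2) holds and $\Delta>0$. Then $\Gamma$ is finite, of diameter at most $2n\Lambda/\Delta$. Moreover, every eigenvalue $\lambda\in(0,\delta)$ of $\Gamma$ satisfies*

$$\delta-\lambda\ge\frac{(\delta-2)\Delta^2}{3n\Lambda^2}.$$

**Proof** Put $\kappa=M+\Delta$, so that $\Delta\le\kappa\le\Lambda$. Let $h$ be the distance from a vertex $u$. Since $|\varphi_j(T)h-h|\le j$ everywhere, we have $|\mathcal Kh-\kappa h|\le n\Lambda$ everywhere. By Lemma 3.3, every vertex $u'$ satisfies

$$\kappa\operatorname{dist}(u,u')\le|\mathcal Kh(u')-\mathcal Kh(u)|+2n\Lambda\le M\operatorname{dist}(u,u')+2n\Lambda.$$

This proves the bound on the diameter. Since $\Gamma$ is locally finite, it is finite.

The second claim is trivial if $\lambda<2$, so assume $\lambda\ge2$. Put $s=\lambda/\delta$, and choose $h\ne0$ with $Th=sh$. Let $\tilde h$ be $h$ with its sign changed on the odd vertices, so that $T\tilde h=-s\tilde h$.

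The plane spanned by $h$ and $\tilde h$ is invariant under $\mathcal K$. It contains no nonzero constant, so $\operatorname{Lip}$ is a norm on it. By Lemma 3.3, both eigenvalues of $\mathcal K$ on this plane have modulus at most $M$. Hence $|\det(\kappa-\mathcal K)|\ge\Delta^2$ there.

The roots $r$ of $U_j$ lie in $(-2,2)$, and $\varphi_j(s)=\prod_r\frac{\lambda-r}{\delta-r}$. Therefore

$$|\varphi_j(\pm s)|\le1\qquad\text{and}\qquad0\le1-\varphi_j(s)\le\frac{j(\delta-\lambda)}{\delta-2}.$$

Write $\kappa-\mathcal K$ in the basis $h,\tilde h$. The entries of its first column are $\kappa-\frac12(K_0+K_1)(s)$ and $\frac12(K_1-K_0)(s)$. Each has modulus at most $n\Lambda(\delta-\lambda)/(\delta-2)$. The entries of its second column have modulus at most $\Lambda$ and $2\Lambda$. So $\Delta^2\le3n\Lambda^2(\delta-\lambda)/(\delta-2)$. □

### 3.3 Choosing the vectors

An orthonormal basis of $W_+$ satisfies (3.2) only when $z_+=z_-=0$. In general we correct it by Temperley-Lieb terms. The cost of the correction is measured by

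$$\Theta=\left(\frac{[n]^2+1}{[n-1]^2}-1\right)(c_+^2+c_-^2)+\frac{4[n]}{[n-1]^2}\,\gamma.\tag{3.5}$$

Let $\pi=1\otimes f_{n-1}-f$. This is a projection of trace $[n-1]$, and $b_\pi=-b_f$ by Lemma 3.2.

**Proposition 3.5** *There are $x_1,\dots,x_k$ satisfying (3.2), with $\rho_\pm=A_\pm f+B_\pm\pi$ for some $A_\pm,B_\pm\ge0$ such that*

$$A_++A_-=\frac k{4d}(8+c_+^2+c_-^2),\qquad B_++B_-=\frac k{4d}(\Theta+c_+^2+c_-^2).$$

*Consequently*

$$\Delta=|b_f(1)|\,\frac k{4d}\,(8-\Theta).\tag{3.6}$$

*In particular, $P_\bullet$ has finite depth whenever $\Theta<8$.*

**Proof** Let $g=F^{-1}f$. The caps on top of $g$ vanish, except for the leftmost one, so $g=(1\otimes f_{n-1})g$. Hence $gg^*$ lies in the span of $f$ and $\pi$. Its coefficient on $f$ is $\eta^2$ and its trace is $d$. Using $[n]^2-1=[n+1][n-1]$, we find

$$gg^*=\eta^2f+(d/[n])^2\pi.$$

The same reasoning, applied at the bottom of $Ff$, gives the same formula for $(Ff)^*(Ff)$.

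Let $(w_i)$ be an orthonormal basis of $W_+$, and put

$$\beta_i=-\tfrac12\langle w_i,z_+\rangle,\qquad\beta_i'=-\tfrac12\langle Fw_i,z_-\rangle.$$

Then $\sum\bar\beta_iw_i=-z_+/2$ and $\sum\bar\beta_i'Fw_i=-z_-/2$. Define

$$x_i=w_i+\alpha_if+\alpha_i'g,\qquad\text{where}\quad\alpha_i+\eta\alpha_i'=\beta_i,\quad\eta\alpha_i+\alpha_i'=\beta_i'.$$

Multiplying out,

$$x_ix_i^*=w_iw_i^*+\bar\beta_iw_i+\beta_iw_i^*+|\beta_i|^2f+(d/[n])^2|\alpha_i'|^2\pi.$$

When we sum over $i$, the terms in $W_+$ cancel. The computation for $Fx_i=Fw_i+\alpha_iFf+\alpha_i'f$ is the same. So (3.2) holds, with

$$A_\pm=\frac kd+\frac{\|z_\pm\|^2}4,\qquad B_+=\frac{d^2}{[n]^2}\sum_i|\alpha_i'|^2,\qquad B_-=\frac{d^2}{[n]^2}\sum_i|\alpha_i|^2.$$

Solving for $\alpha_i$ and $\alpha_i'$ gives

$$(1-\eta^2)^2\sum_i\big(|\alpha_i|^2+|\alpha_i'|^2\big)=\frac{1+\eta^2}4\big(\|z_+\|^2+\|z_-\|^2\big)-\eta\operatorname{Re}\langle Fz_+,z_-\rangle.$$

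Since $1-\eta^2=d[n-1]/[n]^2$, this is the stated formula for $B_++B_-$.

Finally $b_\pm=(A_\pm-B_\pm)b_f$, and $b_f(1)<0$ by Lemma 3.2. This gives (3.6), and Proposition 3.4 gives the last claim. □

*Remark.* The constant 8 is sharp. The planar algebra of the standard representation of $SU(N)$, for $N\ge3$, has infinite depth, with $I=N^2$, $n=3$ and $k=1$. There $c_\pm^2=-\gamma=4I/((I-1)(I-4))$, which gives $\Theta=8$ exactly.

### 3.4 Bounding the imbalance

Both of the following bounds come from the copies of $f_{n-1}$ in $P_{n+1,+}$.

For $y\in P_{n,+}$, let $\hat y$ be the morphism from $n-1$ strands to $n+1$ strands obtained by bending up the bottom right strand of $y$. For $y\in P_{n,-}$, let $\check y$ be obtained by bending up the bottom left strand. Then $\hat y=(Fy)^{\vee}$, and both operations preserve inner products.

For $y,y'\in fP_{n,+}f$, the element $\hat y'^*\hat y$ is the right partial trace of $y'^*y$. It lies in $f_{n-1}P_{n-1}f_{n-1}=\mathbb Cf_{n-1}$, so

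$$\hat y'^*\hat y=\frac{\langle y,y'\rangle}{[n]}f_{n-1}.\tag{3.7}$$

The same holds for $\check y'^*\check y$.

**Lemma 3.6** *Let $L=[n+2]/[n]$. Then $k\le L$, and*

$$c_+^2+c_-^2\le\left(1-\frac kL\right)\left(L-1+\frac2{[n]}\right).$$

**Proof** Let $(w_i)$ be an orthonormal basis of $W_+$. By (3.7), $G=[n]\sum_i\hat w_i\hat w_i^*$ is a projection of trace $k[n]$. It lies under $f_{n+1}$, since every cap annihilates $w_i$. This gives $k\le L$.

The right and left partial traces of $G$ are $[n](\frac kdf+z_+)$ and $[n](\frac kdf+z_-)$. Put

$$u_+=f_{n+1}(z_+\otimes1)f_{n+1},\qquad u_-=f_{n+1}(1\otimes z_-)f_{n+1},\qquad Z=\|z_+\|^2+\|z_-\|^2.$$

Then $\operatorname{Tr}u_\pm=0$ and $\langle G,u_++u_-\rangle=[n]Z$. Apply Cauchy-Schwarz to $G-\frac kLf_{n+1}$ and $u_++u_-$. We get

$$[n]^2Z^2\le k[n]\left(1-\frac kL\right)\|u_++u_-\|^2.\tag{3.8}$$

By (2.1), $f_{n+1}=f\otimes1-\frac{[n]}d\hat f\hat f^*$. By (3.7), $\hat f^*\hat z_+=0$. Hence

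$$u_+=z_+\otimes1-\frac{[n]}d\big(\hat z_+\hat f^*+\hat f\hat z_+^*\big).$$

Pairing with $z_+\otimes1$ gives

$$\|u_+\|^2=\Big(\delta-\frac{2[n]}d\Big)\|z_+\|^2=\frac{[n+2]-[n]}d\|z_+\|^2.$$

The mirror image of this computation gives the same formula for $u_-$ and $z_-$.

Next pair $u_+$ with $1\otimes z_-$. The term $z_+\otimes1$ contributes zero, and

$$\operatorname{Tr}\big(\hat f^*(1\otimes z_-)\hat z_+\big)=\operatorname{Tr}\big((Ff)^*z_-(Fz_+)\big)=\eta\langle Fz_+,z_-\rangle.$$

So $|\langle u_+,u_-\rangle|\le2\|z_+\|\|z_-\|/d\le Z/d$. Therefore $\|u_++u_-\|^2\le([n+2]-[n]+2)Z/d$. Substitute this in (3.8), and use $c_+^2+c_-^2=dZ/k$. □

Put $\vartheta_m=([m]+1)/[m-1]$, which decreases with $m$.

**Lemma 3.7** *Suppose $k=1$. Let $r_\pm\ge1$ be the ratio of the traces of the two minimal projections under $f$ in $P_{n,\pm}$. Then*

$$c_\pm=r_\pm^{1/2}-r_\pm^{-1/2}\qquad\text{and}\qquad\sqrt{r_+r_-}\le\vartheta_{n+1}.$$

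**Proof** Let $Q_\pm$ be the projection of smaller trace. Write $\operatorname{Tr}Q_\pm=t_\pm d$, so that $r_\pm=(1-t_\pm)/t_\pm$. The element $S_\pm=Q_\pm-t_\pm f$ spans $W_\pm$. Dropping subscripts,

$$\|S\|^2=t(1-t)d,\qquad S^2=t(1-t)f+(1-2t)S.$$

Hence $c^2=(1-2t)^2/(t(1-t))=r-2+r^{-1}$.

By (3.7), the morphisms $y_+=([n]/t_+d)^{1/2}\hat Q_+$ and $y_-=([n]/t_-d)^{1/2}\check Q_-$ are isometries on $f_{n-1}$. Their ranges lie under $Q_+\otimes1$ and $1\otimes Q_-$ respectively. We have $y_-^*y_+=\omega f_{n-1}$ for a scalar $\omega$, and taking traces gives

$$\omega=\frac{\langle FQ_+,Q_-\rangle}{d\sqrt{t_+t_-}}.$$

On the other hand,

$$[n]|\omega|^2=\operatorname{Tr}(y_+y_+^*y_-y_-^*)\le\operatorname{Tr}\big((Q_+\otimes1)(1\otimes Q_-)\big)=\frac{t_+t_-d^2}{[n]}.$$

The last equality holds because the partial traces of $Q_\pm$ are multiples of $f_{n-1}$. Thus $|\langle FQ_+,Q_-\rangle|\le t_+t_-d^2/[n]$.

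Now $\langle FQ_+,Q_-\rangle=\langle FS_+,S_-\rangle+t_+t_-\eta d$. Since $W_-$ is one-dimensional, $|\langle FS_+,S_-\rangle|=\|S_+\|\|S_-\|=t_+t_-d\sqrt{r_+r_-}$. Dividing by $t_+t_-d$ gives $\sqrt{r_+r_-}\le(d+1)/[n]$. □

**Proposition 3.8** *If $5\le I\le6\frac15$, then $\Theta<7.99$.*

**Proof** We use the following quantities. Each is increasing in $I$ on this interval.

| Quantity | Formula | Upper bound at $I=6.2$ |
|:---:|:---:|:---:|
| $[5]/[3]$ | $I-2-1/(I-1)$ | $4.01$ |
| $\vartheta_4$ | $\delta-1/(\delta+1)$ | $2.21$ |
| $\vartheta_5^2$ | $(I-1)^2/I$ | $4.3613$ |
| $(\vartheta_5-\vartheta_5^{-1})^2$ | $\vartheta_5^2-2+\vartheta_5^{-2}$ | $2.5906$ |
| $([4]^2+1)/[3]^2-1$ | $(I-3)\big(1-(I-1)^{-2}\big)$ | $3.0817$ |

We first show that

$$\Theta\le4.37\,(c_+^2+c_-^2).\tag{3.9}$$

If $n\ge4$, then $2\gamma\le c_+^2+c_-^2$ and (3.5) give $\Theta\le(\vartheta_n^2-1)(c_+^2+c_-^2)$. Here $\vartheta_n^2-1\le\vartheta_4^2-1<3.89$.

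If $n=3$, then $F^3z_+=z_-$, because $F^3$ is a unitary $*$-anti-isomorphism. So $c_+=c_-$, and $\langle Fz_+,z_-\rangle=\langle z_+,F^2z_+\rangle$. As $(F^2)^3=1$, the real part of this number is at least $-\|z_+\|^2/2$. Hence $\gamma\le c_+^2/2$. Now (3.5) gives $\Theta\le\frac{(I-1)^2}I(c_+^2+c_-^2)$. This proves (3.9).

*Case 1: $k\ge2$.* We have $L\le[5]/[3]<4.01$ and $[n]\ge[3]\ge4$. Lemma 3.6 gives

$$c_+^2+c_-^2\le(1-2/4.01)(3.51)<1.76.$$

So $\Theta<7.7$ by (3.9).

*Case 2: $k=1$ and $n=3$.* Here $r_+=r_-$, so $r_\pm\le\vartheta_4<2.21$ by Lemma 3.7. Then $c_\pm^2<0.67$, and $\Theta<5.9$ by (3.9).

*Case 3: $k=1$ and $n\ge4$.* Put $H_n=([n]^2+1)/[n-1]^2-1$, which decreases with $n$. Since $[n]-1\ge[n-1]$, we have $2[n]/[n-1]^2\le H_n$. So (3.5) gives $\Theta\le H_n(c_++c_-)^2$.

By Lemma 3.7, $c_\pm=2\sinh(\frac12\log r_\pm)$. Since $\sinh$ is superadditive on $[0,\infty)$, that lemma also gives

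$$c_++c_-\le\vartheta_{n+1}-\vartheta_{n+1}^{-1}\le\vartheta_5-\vartheta_5^{-1}.$$

Therefore $\Theta\le3.0817\times2.5906<7.99$. □

### 3.5 Proof of Theorem 1.3

Take the $x_i$ of Proposition 3.5. By Proposition 3.4, it suffices to bound $\Delta$ from below and $\Lambda$ from above, independently of $P_\bullet$.

Lemma 3.2 and the inequality $[m+1]\le\delta[m]$ give

$$|b_f(1)|\ge\delta[n-1]^2/[n]\ge d/\delta^2.$$

By (3.6) and Proposition 3.8, $\Delta\ge0.01/(4\delta^2)$.

By Lemma 3.6, $k\le4$ and $c_+^2+c_-^2<4$. Hence $A_\pm$ and $B_\pm$ are $O(1/d)$. Since $[j]\le q^{j-n}[n]$ for $j\le n$, the sum of the absolute values of the coefficients of $a_f$ and $b_f$ is

$$\frac\delta{[n]}\sum_{j=1}^n[j]^2\le\frac{\delta[n]}{1-q^{-2}}=O(d).$$

The corresponding sum for $a_\pi=\delta[n]\varphi_{n-1}-a_f$ and $b_\pi=-b_f$ is also $O(d)$. Thus $\Lambda=O(1)$. All the implied constants are absolute, because $5\le I\le6\frac15$. □

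## 4 Translations

### 4.1 Supertransitivity and the conductor

Let $\Pi$ be the product of the primes less than 23.

**Proposition 4.1** *Suppose $P_\bullet$ has finite depth and $I\le6\frac15$. If $I$ has conductor $e$, then $n\le1+23\,\Pi e$.*

**Proof** Let $V=X\bar X\in\mathcal C$. Then $\nu_m(V)$ is the trace of the two-click rotation on $P_{m,+}$. For $m<n$ this rotation permutes the basis of Temperley-Lieb diagrams.

Every diagram has a cap joining two adjacent points. A fixed diagram contains all the rotates of that cap, and is determined by them. Therefore

$$\nu_1(V)=1,\qquad\nu_m(V)=2\quad(2\le m<n).\tag{4.1}$$

By Theorem 2.2, $\nu_m(V)=\sum_\theta\omega(\theta)\theta^m$ for a positive measure $\omega$ of total mass $I$ on finitely many roots of unity. The weights $\omega(\theta)$ lie in $\mathbb Q(I)\subset\mathbb Q(\zeta_e)$, by Subsection 2.2. The indicators in (4.1) are rational. Averaging over the Galois group over $\mathbb Q(\zeta_e)$ therefore gives

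$$1=\sum_\theta\omega(\theta)\big(R_e(\theta^m)-R_e(\theta)\big)\qquad(2\le m<n).\tag{4.2}$$

By Lemma 2.4, $|R_e(\theta)|\le1/22$ whenever $\theta^{\Pi e}\ne1$.

Suppose $n>1+23\,\Pi e$. The integers $m_j=1+j\Pi e$, for $1\le j\le23$, are then less than $n$. They are pairwise coprime. Indeed, a common prime factor of $m_i$ and $m_j$ would not divide $\Pi e$, so it would divide $i-j$, and hence $\Pi$.

It follows that the sets

$$Y_j=\{\theta:\ \theta^{\Pi e}\ne1,\ \theta^{m_j\Pi e}=1\}$$

are disjoint. Choose $j$ with $\omega(Y_j)\le I/23$, and take $m=m_j$ in (4.2).

If $\theta^{\Pi e}=1$, then $\theta^m=\theta$ and the term vanishes. For the other $\theta\notin Y_j$, the difference has modulus at most $2/22$. For $\theta\in Y_j$, it has modulus at most $1+1/22$. Hence

$$1\le\frac I{11}+\frac I{23}<0.84,$$

a contradiction. □

### 4.2 Conjugates of the index

**Proposition 4.2** *Fix $B<8$. Let $(\beta_i)$ be cyclotomic integers whose conductors $e_i$ tend to infinity. Suppose all conjugates of $\beta_i$ lie in $[0,B]$, and $\beta_i$ is the largest of them. Then, along a subsequence, there are conjugates $\beta_i'\ne\beta_i$ with*

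$$e_i(\beta_i-\beta_i')\to0.$$

**Proof** By Theorem 2.3, along a subsequence we can write $\beta_i=\Phi(u_i)$. Here $\Phi$ is a fixed Laurent polynomial in $r$ variables with cyclotomic integer coefficients, and $u_i$ is a torsion point of the torus $\mathbb T^r$. Choose the subsequence and the representation so that $r$ is minimal. Then $r\ge1$, since $e_i\to\infty$. Let $\mathbb Q(\zeta_\ell)$ contain the coefficients of $\Phi$.

*Step 1: equidistribution.* Minimality has two consequences.

First, the exponents of $\Phi$ span $\mathbb Q^r$. Otherwise a change of coordinates in $GL_r(\mathbb Z)$ removes a variable.

Second, for each nonzero $m\in\mathbb Z^r$, the order of $u_i^m$ tends to infinity. Otherwise, along a subsequence, $u_i^m$ is constant for some primitive $m$. We could then make $u^m$ a coordinate and substitute its value.

Fix an automorphism $\tau$ of $\mathbb Q(\zeta_\ell)$, and consider the points $\sigma(u_i)$, where $\sigma$ runs over the extensions of $\tau$. By Lemma 2.4, the average of each nontrivial character of $\mathbb T^r$ over these points tends to zero. So they equidistribute in $\mathbb T^r$.

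Let $\Phi^\tau$ be obtained by applying $\tau$ to the coefficients of $\Phi$. Since $\Phi^\tau(\sigma u_i)=\sigma(\beta_i)$, we conclude that

$$\Phi^\tau(\mathbb T^r)\subset[0,B]\quad\text{for every }\tau.\tag{4.3}$$

*Step 2: $r=1$.* Suppose $r\ge2$, and fix a plane spanned by two exponents of $\Phi$. Among the exponents in this plane, choose $m,m'$ spanning a parallelogram of largest area. An exponent of the form $am+bm'$ then has $|a|,|b|\le1$.

Average $\Phi^\tau$ over the subgroup on which $u^m=u^{m'}=1$. The result is a function

$$\Psi(x,y)=\sum_{a,b\in\{-1,0,1\}}\tau(\xi_{ab})\,x^ay^b$$

on $\mathbb T^2$ with values in $[0,B]$, where $\xi_{ab}$ is the coefficient of $u^{am+bm'}$ in $\Phi$. Since $\Psi$ is real,

$$\Psi(x,y)-\Psi(-x,-y)=4\operatorname{Re}\big(\tau(\xi_{10})x+\tau(\xi_{01})y\big).$$

Maximizing over $x$ and $y$ gives $|\tau(\xi_{10})|+|\tau(\xi_{01})|\le B/4<2$. Hence $|\tau(\xi_{10}\xi_{01})|<1$ for every $\tau$. This is impossible for a nonzero algebraic integer.

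*Step 3: the circle.* Now $\Phi$ is a real, nonconstant trigonometric polynomial, of degree $D$ say. Let $x_0$ be a point where it attains its maximum. Let $N$ be the order of $u_i$. Then $e_i\le\ell N$, so $N\to\infty$.

The conjugates of $u_i$ over $\mathbb Q(\zeta_\ell)$ are the points $\exp(2\pi\sqrt{-1}\,a/N)$ with $a$ prime to $N$ and in a fixed invertible class modulo $\gcd(\ell,N)$. By inclusion-exclusion, an interval of length $N^{1/3}$ contains at least

$$N^{1/3}\frac{\phi(N)}{\ell N}-O\big(2^{\#\{p\,:\,p\mid N\}}\big)$$

such integers $a$. This tends to infinity. So for large $i$, more than $2D$ of these conjugates lie within $O(N^{-2/3})$ of $x_0$.

At each of them, $\Phi$ is a conjugate of $\beta_i$ and equals $\Phi(x_0)-O(N^{-4/3})$. Since $\Phi$ takes each value at most $2D$ times, one of these values is a conjugate $\beta_i'\ne\beta_i$. Then $\beta_i'<\beta_i\le\Phi(x_0)$, and so

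$$e_i(\beta_i-\beta_i')=O(N^{-1/3}).\qquad\square$$

### 4.3 Proof of Theorem 1.1

**Proof of Theorem 1.4** Suppose there is a sequence of planar algebras satisfying the hypotheses of Theorem 1.3, with $n_i\to\infty$. By that theorem they have finite depth. So their indices $I_i$ are cyclotomic integers, with all conjugates in $(0,I_i]$.

By Proposition 4.1, the conductors satisfy $n_i\le24\,\Pi e_i$. In particular $e_i\to\infty$.

If $I_i'\ne I_i$ is a conjugate of $I_i$, then $\sqrt{I_i'}$ is an eigenvalue of the principal graph. Theorem 1.3(2) gives

$$I_i-I_i'\ \ge\ \sqrt{I_i}-\sqrt{I_i'}\ \ge\ \frac c{n_i}\ \ge\ \frac c{24\,\Pi e_i}.$$

This contradicts Proposition 4.2 with $B=6\frac15$. □

**Proof of Theorem 1.1** By Theorem 1.2, we need only consider 2-supertransitive planar algebras, other than Temperley-Lieb, with index in $(5\frac14,6\frac15]$. These have finite depth by Theorem 1.3.

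Apply Theorems 1.3 and 1.4 to such a planar algebra and to its dual. Both principal graphs have diameter bounded by an absolute constant, and valence at most 6. So only finitely many pairs of principal graphs occur. By Ocneanu rigidity, each pair belongs to only finitely many subfactor planar algebras. □

## References

[AMP23] Afzaly, Morrison, Penneys. *The classification of subfactors with index at most $5\frac14$.* Mem. Amer. Math. Soc. 284 (2023). arXiv:1509.00038.

[BDKM26] Bajpai, Das, Kedlaya, Mello. *On the classification of small cyclotomic integers.* arXiv:2609.05853.

[BH96] Bisch, Haagerup. *Composition of subfactors: new examples of infinite depth subfactors.* Ann. Sci. École Norm. Sup. 29 (1996).

[BP14] Bigelow, Penneys. *Principal graph stability and the jellyfish algorithm.* Math. Ann. 358 (2014). arXiv:1208.1564.

[CG18] Calegari, Guo. *Abelian spiders and real cyclotomic integers.* Trans. Amer. Math. Soc. 370 (2018).

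[CMS11] Calegari, Morrison, Snyder. *Cyclotomic integers, fusion categories, and subfactors.* Comm. Math. Phys. 303 (2011). arXiv:1004.0665.

[ENO05] Etingof, Nikshych, Ostrik. *On fusion categories.* Ann. of Math. 162 (2005).

[Haa94] Haagerup. *Principal graphs of subfactors in the index range $4<[M:N]<3+\sqrt2$.* In Subfactors (Kyuzeso, 1993), World Scientific, 1994.

[IJMS12] Izumi, Jones, Morrison, Snyder. *Subfactors of index less than 5, part 3: quadruple points.* Comm. Math. Phys. 316 (2012).

[JMS14] Jones, Morrison, Snyder. *The classification of subfactors of index at most 5.* Bull. Amer. Math. Soc. 51 (2014). arXiv:1304.6141.

[Jon12] Jones. *Quadratic tangles in planar algebras.* Duke Math. J. 161 (2012).

[JP11] Jones, Penneys. *The embedding theorem for finite depth subfactor planar algebras.* Quantum Topol. 2 (2011).

[LMP15] Liu, Morrison, Penneys. *1-supertransitive subfactors with index at most $6\frac15$.* Comm. Math. Phys. 334 (2015). arXiv:1310.8566.

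[Lox72] Loxton. *On the maximum modulus of cyclotomic integers.* Acta Arith. 22 (1972).

[Mor14] Morrison. *An obstruction to subfactor principal graphs from the graph planar algebra embedding theorem.* Bull. Lond. Math. Soc. 46 (2014).

[MPPS12] Morrison, Penneys, Peters, Snyder. *Subfactors of index less than 5, part 2: triple points.* Internat. J. Math. 23 (2012).

[MS12] Morrison, Snyder. *Subfactors of index less than 5, part 1: the principal graph odometer.* Comm. Math. Phys. 312 (2012). arXiv:1007.1730.

[NS07] Ng, Schauenburg. *Frobenius-Schur indicators and exponents of spherical categories.* Adv. Math. 211 (2007).

[Oll09] Ollivier. *Ricci curvature of Markov chains on metric spaces.* J. Funct. Anal. 256 (2009).

[Pen15] Penneys. *Chirality and principal graph obstructions.* Adv. Math. 273 (2015). arXiv:1307.5890.

[Pop90] Popa. *Classification of subfactors: the reduction to commuting squares.* Invent. Math. 101 (1990).

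[Pop95] Popa. *An axiomatization of the lattice of higher relative commutants of a subfactor.* Invent. Math. 120 (1995).

[PT12] Penneys, Tener. *Subfactors of index less than 5, part 4: vines.* Internat. J. Math. 23 (2012). arXiv:1010.3797.

[Reu23] Reutter. *Uniqueness of unitary structure for unitarizable fusion categories.* Comm. Math. Phys. 397 (2023).

[Sny13] Snyder. *A rotational approach to triple point obstructions.* Anal. PDE 6 (2013).
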